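\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{exa}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Mgn}{\mathcal M_g^n}
\newcommand{\Mbar}{\overline{M_g^n}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Images of algebro-geometric subgroups]{Linear and nonlinear images of algebro-geometric subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

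\begin{abstract}
We prove that a finite rank representation of the mapping class group of a closed surface of genus $g\geq2$, over any field, has finite image as soon as it is finite on the monodromy group of one non-isotrivial algebraic family of curves. Eyssidieux and Funar proved this for unitary representations and $g\geq 3$, and asked about the semi-simple case. We also treat pointed curves, and show that these monodromy groups detect boundedness and integrality. Linearity is essential: in every genus $g\geq2$ we find such a monodromy group whose normal closure has infinite index.

\vspace{0.2cm}
\noindent 2020 MSC Classification: 14H10, 57K20 (Primary), 20F65, 32G15, 32Q30 (Secondary).

\vspace{0.2cm}
\noindent Keywords: Mapping class group, moduli space of curves, pluriharmonic map, nef class, Veech group, Dehn filling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements}

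\subsection{Motivation}
Eyssidieux and Funar \cite{EF} call a subgroup of the mapping class group \emph{algebro-geometric} if it is the monodromy group of a non-isotrivial algebraic family of curves. Such a subgroup usually has infinite index. Nevertheless, by \cite[Theorem 1]{EF}, for closed surfaces of genus $g\geq3$ it has infinite image under every finite rank unitary representation with infinite image. For pointed surfaces the same holds if the representation is infinite on the point-pushing subgroups.

Their proof applies the results of Gibney, Keel and Morrison \cite{GKM} to a Shafarevich morphism defined on the moduli space of stable curves. It covers semi-simple complex representations in which Dehn twists have finite order, and the case of arbitrary semi-simple representations is left open in \cite[\S1.4, \S2.1]{EF}. Shafarevich morphisms of open varieties are now available \cite{DYK,BBT}, but \cite{GKM} requires information on the Deligne--Mumford boundary.

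We remove every assumption on the representation other than finite rank, and we include genus two. One is then led to ask whether the statement holds for all homomorphisms with infinite image. We show that it does not.

\subsection{Definitions}
Throughout, $g\geq2$ and $n\geq0$. We write $\Gamma=\PMod(\Sigma_g^n)$ for the pure mapping class group of the genus $g$ surface with $n$ marked points. It is the fundamental group of the complex moduli stack $\Mgn$. The coarse moduli space of stable pointed curves is $\Mbar$. The \emph{geometric surface subgroup} $K_i\cong\pi_1(\Sigma_g^{n-1})$ is the kernel of the homomorphism forgetting the $i$-th point. The Dehn twist along a curve $a$ is $T_a$.

A \emph{family} is an algebraic map $f:C\to\Mgn$ from a smooth connected curve, not necessarily complete. Its monodromy group is $\Lambda_f=f_*\pi_1(C)$. We call $f$ \emph{horizontal} if the underlying family of unpointed curves is non-isotrivial. We say that \emph{the $i$-th point moves} if the family which retains only that point is non-isotrivial. A non-isotrivial family is horizontal when $n=0$, and has a moving point when $n\geq1$.

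\subsection{Restricting linear representations}

\begin{theoi}\label{linear}
Let $g\geq2$, let $k$ be any field, and let $\rho:\Gamma\to GL_N(k)$ have infinite image. Let $f:C\to\Mgn$ be a family. Then $\rho(\Lambda_f)$ is infinite in each of the following cases.
\begin{enumerate}
\item The family is horizontal.
\item For some $i$, the $i$-th point moves and $\rho(K_i)$ is infinite, and in addition $\rho$ is semi-simple, or $\operatorname{char}k>0$, or $n=1$.
\end{enumerate}
\end{theoi}

This contains \cite[Theorem 1]{EF} and its extension to all semi-simple representations. Part (1) needs no hypothesis on the $K_i$. The additional condition in (2) cannot be dropped for any $g\geq2$ and $n\geq2$, and $\Gamma$ cannot be replaced by a subgroup of finite index; see section \ref{examples}.

\subsection{Boundedness and integrality}
A matrix over a local field, archimedean or not, is \emph{distal} if all its eigenvalues have absolute value one. A group of matrices is distal if all its elements are. Theorem \ref{linear} will follow from a more precise result.

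\begin{theoi}\label{distal}
Let $g\geq2$, let $\K$ be a local field and $\rho:\Gamma\to GL_N(\K)$ a representation. Suppose that $\rho(\Lambda_f)$ is distal for a family $f$.
\begin{enumerate}
\item If $f$ is horizontal, then $\rho(\Gamma)$ is distal.
\item If the $i$-th point moves, then $\rho(K_i)$ is distal.
\end{enumerate}
\end{theoi}

For instance, a semi-simple complex representation of $\Gamma$ is unitary as soon as it is unitary on one horizontal family.

\begin{coroi}\label{integral}
Let $f$ be horizontal, let $A$ be a commutative ring, and let $\rho:\Gamma\to GL_N(A)$ be a representation. The coefficients of the characteristic polynomials of elements of $\rho(\Gamma)$ are integral over the subring generated by those of elements of $\rho(\Lambda_f)$. In particular, restriction is a finite morphism from the $GL_N(\C)$-character variety of $\Gamma$ to that of $\Lambda_f$.
\end{coroi}

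\subsection{Teichm\"uller curves and nonlinear quotients}

\begin{theoi}\label{nonlinear}
For every $g\geq2$ there is a non-isotrivial family $f:C\to\mathcal M_g$ such that the quotient $Q$ of $\Mod(\Sigma_g)$ by the normal closure of $\Lambda_f$ is infinite.
\end{theoi}

The unitary representation of $\Mod(\Sigma_g)$ on $\ell^2(Q)$ has infinite image and is trivial on $\Lambda_f$. So the finite rank assumption is necessary, already in \cite[Theorem 1]{EF}. By Theorem \ref{linear}, all finite rank representations of $Q$ have finite image. Our curve $C$ is a finite cover of the Teichm\"uller curve of the double regular $(2g+1)$-gon. We do not know whether there are examples with $C$ complete.

\section{Proof of Theorem \ref{distal}}

We keep the idea of \cite{EF}, which is to combine non-abelian Hodge theory with \cite{GKM}. In place of a Shafarevich morphism we attach to $\rho$ a real nef class on $\Mbar$. This is possible whenever Dehn twists have distal images.

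Distality is unaffected by semi-simplification, by finite extensions of $\K$, and by passing to subgroups of finite index. By Burnside's theorem an absolutely semi-simple distal group is relatively compact. Over a non-archimedean field every finitely generated distal group is therefore relatively compact: in a block triangular form, conjugate so as to make the off-diagonal blocks of the generators integral.

\subsection{Dehn twists}
Part (1) below is due to Bridson \cite{Br}, see also \cite{AS}. We adapt his argument to genus two. A curve is called \emph{essential} if it does not bound a disc in the closed surface.

\begin{lem}\label{twists}
Let $\rho:\Gamma\to GL_N(\K)$ be a representation.
\begin{enumerate}
\item If $g\geq3$, all Dehn twists have distal images.
\item The same holds for $g=2$ if some positive multitwist involving an essential curve has distal image.
\item Every simple nonseparating loop in $K_i$ has distal image.
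\end{enumerate}
\end{lem}

\begin{proof}
For commuting $x,y\in\Gamma$ with joint eigenvalues $(x_j,y_j)$, put
\[\langle x,y\rangle=\sum_j\log|x_j|\,\log|y_j|.\]
Then $\rho(x)$ is distal if and only if $\langle x,x\rangle=0$. The function $\langle x,\cdot\rangle$ is a homomorphism on the centralizer of $x$, being a combination of the functions $\log|\det|$ on the generalized eigenspaces of $\rho(x)$.

Let $S$ be a component of the surface cut along a curve $a$. We obtain a homomorphism $\langle T_a,\cdot\rangle:\PMod(S)\to\R$. The group $H_1(\PMod(S);\R)$ vanishes if $S$ has genus at least two, and is unchanged by forgetting the marked points if $S$ has genus one \cite[Theorem 5.1]{Ko}. Thus $\langle T_a,T_a\rangle=0$ if $g\geq3$ or if $a$ is not essential. This proves (1).

Let $g=2$, and let $\alpha\geq0$ be the common value of $\langle T_a,T_a\rangle$ for nonseparating $a$. Fix such an $a$. After forgetting the points, a curve $b\subset S$ is trivial, parallel to the boundary, nonseparating, or the boundary of a one-holed torus. The chain relations $(T_1T_2T_3)^4=T_{\partial_1}T_{\partial_2}$ and $(T_1T_2)^6=T_\partial$ give respectively
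\[\langle T_a,T_b\rangle=0,\quad \alpha,\quad \alpha/6,\quad 2\alpha.\]
If $a$ is essential and separating, symmetry and the second relation give $\langle T_a,T_a\rangle=24\alpha$, and $\langle T_a,T_b\rangle\in\{0,2\alpha,24\alpha\}$ for $b$ disjoint from $a$. Twists along inessential curves pair to zero with every commuting element. So all pairings of commuting twists are nonnegative. A multitwist $x$ as in (2) has $0=\langle x,x\rangle\geq\alpha$, and (2) follows.

A loop as in (3) has the form $x=T_aT_b^{-1}$, where $a,b$ are disjoint, nonseparating, and parallel in the closed surface. For $g\geq3$ we use (1). For $g=2$ we have $\langle x,x\rangle=\alpha-2\alpha+\alpha=0$.
\end{proof}

\subsection{The nef class of a representation}
A real class in $H^2$ of a projective variety is \emph{nef} if it has nonnegative degree on all curves. For $D\in H^2(\Mbar;\R)$ and a family over $C$, we write $D\cdot C$ for the degree of $D$ on the smooth completion of $C$.

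\begin{prop}\label{nefclass}
Suppose that all Dehn twists have distal images under $\rho:\Gamma\to GL_N(\K)$. Then there is a nef class $D\in H^2(\Mbar;\R)$ such that, for every family $f:C\to\Mgn$,
\[D\cdot C=0\iff\rho(\Lambda_f)\text{ is distal}.\]
\end{prop}

By \cite{BP} there is a variety $X$, finite \'etale over $\Mgn$, such that the normalization $\overline X$ of $\Mbar$ in $X$ is smooth with normal crossing boundary. If a punctured disc in $X$ extends to a disc in $\overline X$, a power of its monodromy is a multitwist. All these local monodromies therefore have distal images. We may assume that $\rho$ is absolutely semi-simple.

It suffices to find a normal variety $Z$, finite and surjective over $\overline X$, and a nef class $\xi$ on $Z$ with the stated property for the curves of $Z$ meeting the preimage of $X$. Indeed, we may then enlarge $Z$ to a Galois cover of $\Mbar$. The sum of the Galois translates of $\xi$ is the pull-back of a class $D$, which has the required property.

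\begin{proof}[Proof for archimedean $\K$]
Take $\K=\C$. By Mochizuki \cite[Part 5]{Mo2}, the semi-simple local system on $X$ has a tame pure imaginary pluriharmonic metric, unique up to flat automorphisms. Its pull-back to an algebraic curve is again tame and pure imaginary, and the pulled-back local system is semi-simple. Hence the Higgs field $\theta$ vanishes on a curve exactly when the monodromy there is unitary, or equivalently distal.

The eigenvalues of the residues of $\theta$ are proportional to the logarithms of the absolute values of the eigenvalues of the local monodromy \cite[\S5]{Si}. So the residues are nilpotent. By \cite[Proposition 4.1]{Mo1}, $\theta$ is then bounded for the Poincar\'e metric. Consider a small polydisc in $\overline X$ with boundary divisor $z_1\cdots z_l=0$. The closed semi-positive form $\Omega=\sqrt{-1}\operatorname{tr}(\theta\wedge\theta^*)$ satisfies there, for some constant $c$,
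\[\Omega\leq c\,dd^c\psi,\qquad \psi=|z|^2-\sum_{a\leq l}\log(-\log|z_a|^2).\]

We now argue as in \cite{CD}. By Skoda's theorem, the extension of $\Omega$ by zero is a closed positive current on $\overline X$. Write it locally as $dd^c\varphi$. Both $\varphi$ and $c\psi-\varphi$ are plurisubharmonic, hence locally bounded above, so
\begin{equation}\label{loglog}
c\psi-O(1)\leq\varphi\leq O(1).
\end{equation}
All Lelong numbers therefore vanish, and the class $\xi$ of the current is nef \cite[Corollary 6.4]{Dem}. By \eqref{loglog}, its pull-back to the completion of a curve $C\to X$ has no mass at the punctures. Thus $\xi\cdot C=\int_C\Omega$, which is zero exactly when $\theta$ vanishes on $C$. We take $Z=\overline X$.
\end{proof}

\begin{proof}[Proof for non-archimedean $\K$]
We extend the reduction map of Katzarkov and Eyssidieux \cite{Ka,E} across the boundary. Let $X'\to X$ be a finite \'etale cover on which the Zariski closure of the monodromy is a connected reductive group, and let $\mathcal B$ be its enlarged Bruhat--Tits building. By \cite[Theorems A and C]{DM}, which extend \cite{GS,BDDM}, there is a locally Lipschitz $\pi_1(X')$-equivariant map $u:\widetilde X\to\mathcal B$ with the following properties.
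\begin{enumerate}
\item[(a)] It is harmonic on every holomorphic disc.
\item[(b)] On a punctured disc which extends to a compactification, and whose monodromy has translation length zero, it has finite energy near the puncture.
\item[(c)] Off a proper Zariski closed set, it locally takes values in an apartment. Apply a fixed finite, Weyl invariant, spanning set of linear forms to $\partial u$. On a finite ramified cover of $X'$, the resulting $1$-forms extend to logarithmic forms $\eta_1,\dots,\eta_m$.
\end{enumerate}
Let $\pi:Y\to\overline X$ be a smooth projective model of this cover, with normal crossing boundary, and put $Y^\circ=\pi^{-1}(X)$. On a dense Zariski open set $U\subset Y^\circ$ we have, for real tangent vectors $v$ and with uniform constants,
\begin{equation}\label{comparable}
|du(v)|\asymp\sum_j|\operatorname{Re}\eta_j(v)|.
\end{equation}
All local monodromies fix a point of $\mathcal B$. By (b), the $\eta_j$ are square integrable on general discs transverse to the boundary. Hence they are holomorphic on $Y$.

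\smallskip
\emph{Step 1. For a curve $C\to Y^\circ$ the following are equivalent: the monodromy is distal; $u$ is constant on $\widetilde C$; all $\eta_j$ vanish on $C$.}

If $u$ is constant on $\widetilde C$, the monodromy fixes a point, so it is relatively compact. Conversely, a distal monodromy group fixes a point $y\in\mathcal B$. The function $h=d(u,y)$ descends to $C$. It is subharmonic and has finite energy by (b), so it is constant, since $C$ is a compact curve minus finitely many points. The inequality $\Delta h^2\geq2|du|^2$ for harmonic maps \cite{GS} shows that $u$ is constant on $\widetilde C$.

Every smooth path in $Y^\circ$ is a $C^1$-limit of paths in $U$. So \eqref{comparable} bounds the displacement of $u$ along any path by a multiple of $\sum_j\int|\eta_j|$. Thus $u$ is constant on $\widetilde C$ if the $\eta_j$ vanish on $C$. Conversely, suppose that $u$ is constant on a small disc in $C$, and approximate this disc by holomorphic discs meeting $U$. The diameters of their images under $u$ tend to zero. By the inequality above, so do their energies on smaller discs. Passing to the limit in \eqref{comparable}, the $\eta_j$ vanish on $C$.

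\smallskip
\emph{Step 2. The $\eta_j$ vanish on every curve contracted by $\pi$.}

Take a polydisc centered at the image of the curve. Pass to the cover with coordinates $w$ given by $z_a=w_a^e$ for the boundary coordinates, with $e$ sufficiently divisible. The elementary symmetric functions of the values of $\eta_j$ on the sheets of $\pi$ are symmetric differentials on a Zariski open part of the $w$-polydisc. They are locally bounded over $X$, because $u$ is locally Lipschitz. They are also bounded near a general boundary point, where each sheet extends to a holomorphic map into $Y$. By the Riemann and Hartogs theorems they extend holomorphically.

Consequently $|\eta_j|\leq c|dw|$ near the center. By continuity this holds on a resolution of the pull-back of $Y$ to the $w$-polydisc. On the central fiber $w$ is constant, which proves the claim.

\smallskip
\emph{Step 3.} Let $J$ be the quotient of $\operatorname{Alb}(Y)$ by the largest abelian subvariety on which all $\eta_j$ vanish. The map $Y\to J$ contracts a curve if and only if all $\eta_j$ vanish on it. By Step 2 it factors through the Stein factorization $Y\to Z\to\overline X$ of $\pi$. By Step 1, the pull-back $\xi$ to $Z$ of an ample class of $J$ has the required property.
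\end{proof}

\subsection{Real nef classes on $\Mbar$}
The next statement is a version of \cite[Theorem 0.9]{GKM} for real classes. We derive it from the inequalities in that paper. Let $C_i$ be a fiber of the map $\Mgn\to\mathcal M_g^{n-1}$ forgetting the $i$-th point. Its monodromy group is $K_i$.

\begin{prop}\label{realnef}
Let $D\in H^2(\Mbar;\R)$ be nef, and let $C\to\Mgn$ be a family with $D\cdot C=0$. If the family is horizontal, then $D=0$. If the $i$-th point moves, then $D\cdot C_i=0$.
\end{prop}

\begin{proof}
By \cite{AC} we can write, in the usual notation,
\[D=a\lambda-b\,\delta_{\rm irr}-\sum b_{h,I}\,\delta_{h,I}.\]
Here $\delta_{0,\{i\}}=-\psi_i$, each class $\delta_{h,I}=\delta_{g-h,I^c}$ occurs once, and $b_{h,I}=b_{g-h,I^c}$. Intersecting with one-dimensional strata gives the following inequalities \cite[Theorem 2.1]{GKM}, which thus hold for real nef classes:
\begin{enumerate}
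\item[(F1)] $a-12b+b_{1,\emptyset}\geq0$;
\item[(F2)] $b\geq0$ if $g\geq3$;
\item[(F3)] $b_{h,I}\geq0$ if $0\leq h\leq g-2$;
\item[(F4)] $2b\geq b_{h,I}$ if $1\leq h\leq g-1$;
\item[(F5)] $b_{h,I}+b_{h',I'}\geq b_{h+h',I\cup I'}$ if $h+h'\leq g-1$ and $I\cap I'=\emptyset$.
\end{enumerate}
Let $\omega_i=\psi_i-\sum_{I\ni i,\,|I|\geq2}\delta_{0,I}$ be the pull-back of $\psi$ from $\overline{M_g^1}$. Put
\[c_i=b_{0,\{i\}},\qquad e_I=\sum_{i\in I}c_i-b_{0,I},\qquad
\beta=10\lambda-\delta_{\rm irr}-2\sum_{0<h<g}\delta_{h,I}.\]
Then
\begin{equation}\label{decomp}
D=(a-10b)\lambda+b\beta+\sum_ic_i\omega_i+\sum_{|I|\geq2}e_I\delta_{0,I}+\sum_{0<h<g}(2b-b_{h,I})\delta_{h,I}.
\end{equation}

Every term has nonnegative degree on $C$. Indeed, $a-10b\geq2b-b_{1,\emptyset}\geq0$ by (F1) and (F4). The coefficients in the three sums are nonnegative by (F3), (F5) and (F4). The classes $\lambda$ and $\omega_i$ are nef, and $C$ is not contained in the boundary. Finally, $\beta$ is pulled back from $\overline{M_g}$. It is zero for $g=2$, by Mumford's relation. For $g\geq3$ we use Moriwaki's inequality \cite{Mor}
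\[(8g+4)\lambda\cdot C\geq\Big(g\,\delta_{\rm irr}+\sum_{1\leq h\leq g/2}4h(g-h)\delta_h\Big)\cdot C,\]
which gives $\beta\cdot C\geq(2-4/g)\,\lambda\cdot C$, together with (F2). As $D\cdot C=0$, every term of \eqref{decomp} has degree zero on $C$.

Suppose that the family is horizontal. Then $\lambda\cdot C>0$ and $\omega_i\cdot C>0$ by Arakelov's theorem \cite{Ar}. So $a=10b$, $b\beta=0$ and all $c_i=0$. It follows that $0\leq e_I=-b_{0,I}\leq0$. If $g\geq3$, then $b=0$, and (F3), (F4) give $b_{h,I}=0$ for $1\leq h\leq g/2$. If $g=2$, then $a=10b$ forces $b_{1,\emptyset}=2b$. For $I^c\neq\emptyset$, (F5) gives
\[b_{1,I}=b_{1,I}+b_{0,I^c}\geq b_{1,\{1,\dots,n\}}=b_{1,\emptyset}=2b,\]
so all $b_{1,I}$ equal $2b$. In both cases $D=0$.

Suppose now that the family is not horizontal and that the $i$-th point moves. After a base change, it is given by maps $x_1,\dots,x_n$ from the completion of $C$ to a fixed curve, and $\omega_j\cdot C=(2g-2)\deg x_j$. Thus $c_j=0$ whenever $x_j$ is nonconstant, and in particular $c_i=0$. Let $j\neq i$. If $x_j$ is nonconstant, then $0\leq e_{\{i,j\}}=-b_{0,\{i,j\}}\leq0$. If $x_j$ is constant, then $x_i$ meets it, so $\delta_{0,I}\cdot C>0$ for some $I\supset\{i,j\}$. By (F5), $0\leq e_{\{i,j\}}\leq e_I=0$. Therefore
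\[D\cdot C_i=(2g-2)c_i+\sum_{j\neq i}e_{\{i,j\}}=0.\qedhere\]
\end{proof}

\subsection{Conclusion of the proof}
Assume first that all Dehn twists have distal images. The class $D$ of Proposition \ref{nefclass} satisfies $D\cdot C=0$. If the $i$-th point moves, then $D\cdot C_i=0$, so $\rho(K_i)$ is distal. If $f$ is horizontal, then $D=0$, so $\rho$ is distal on every family. By the Lefschetz theorem, the fundamental group of some curve in $X$ surjects onto $\pi_1(X)$. Hence $\rho(\Gamma)$ is distal. By Lemma \ref{twists}(1), this settles the case $g\geq3$.

Let $g=2$ and let $f$ be horizontal. Since $M_2$ is affine, the unpointed family degenerates at some puncture of $C$. By the Picard--Lefschetz formula, $\Lambda_f$ contains a positive multitwist involving an essential curve. Lemma \ref{twists}(2) reduces us to the previous paragraph.

It remains to prove (2) for $g=2$. We may assume that $\rho|_{K_i}$ is a sum of absolutely irreducible representations $W$. The linear span of $\rho(K_i)$ is then the product of the algebras $\operatorname{End}(W)$, one for each isomorphism class. Let $\rho'$ be the action of $\Gamma$ on this span by conjugation. It is distal on $\Lambda_f$.

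Let $a$ be a nonseparating curve and $w\in K_i$. Twisting the loop $w$ along $a$ gives
\[T_a^m\,w\,T_a^{-m}=w_0v_1^mw_1\cdots v_l^mw_l\qquad(m\in\Z),\]
where $w_j,v_j\in K_i$ do not depend on $m$, and each $v_j$ is conjugate to a simple loop parallel to $a$. By Lemma \ref{twists}(3), the image of this product grows at most polynomially in $|m|$. Hence $\rho'(T_a)$ is distal. By Lemma \ref{twists}(2) and the first paragraph, $\rho'(K_i)$ is distal.

So all eigenvalues of $w\in K_i$ on $W$ have the same absolute value, namely $|\det(w|_W)|^{1/\dim W}$. This homomorphism is trivial on simple nonseparating loops by Lemma \ref{twists}(3), and these generate $K_i$. Thus $\rho(K_i)$ is distal. \qed

\section{Proofs of Theorem \ref{linear} and Corollary \ref{integral}}

\subsection{Reduction to local fields}
We use two standard facts from \cite{Ti}. If a nonzero element of a finitely generated field is not a root of unity, the field embeds in a local field in which this element has absolute value different from one. A finitely generated linear group all of whose eigenvalues are roots of unity is virtually unipotent.

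\begin{proof}[Proof of Theorem \ref{linear}]
Suppose that $\rho(\Lambda_f)$ is finite. The matrix entries of $\rho$ generate a finitely generated field. By the two facts and Theorem \ref{distal}, $\rho(\Gamma)$ is virtually unipotent in case (1), and $\rho(K_i)$ is virtually unipotent in case (2).

In case (1), the group $\rho(\Gamma)$ is infinite, finitely generated and virtually nilpotent. So one of its finite index subgroups has a surjection $\chi$ onto $\Z$. Inducing the character $2^\chi$ gives a complex representation of $\rho(\Gamma)$, hence of $\Gamma$, which is finite on $\Lambda_f$ and is not distal. This contradicts Theorem \ref{distal}.

In case (2), the largest normal unipotent subgroup of $\rho(K_i)$ has finite index in $\rho(K_i)$ and is normal in $\rho(\Gamma)$. It is trivial if $\rho$ is semi-simple. It is finite if $\operatorname{char}k>0$, being finitely generated, nilpotent and torsion. Either way $\rho(K_i)$ is finite, a contradiction. Finally, let $n=1$ and suppose that $f$ is not horizontal. Then a finite cover of $C$ dominates a fiber $C_1$, so $\Lambda_f$ contains a finite index subgroup of $K_1$. This is again a contradiction.
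\end{proof}

\begin{proof}[Proof of Corollary \ref{integral}]
We may assume that $A$ is finitely generated over $\Z$ and, working modulo each minimal prime, that it is a domain. The subring $B$ generated by the coefficients attached to $\Lambda_f$ is finitely generated \cite{Do,Se}.

Suppose that a coefficient $t$ attached to an element of $\Gamma$ is not integral over $B$. Then $t^{-1}$ is not a unit of $B[t^{-1}]$, so it vanishes at a closed point $x$ of $\operatorname{Spec}B[t^{-1}]$. The image of $\operatorname{Spec}A[t^{-1}]$ contains a dense open set. Choose a one-dimensional integral closed subscheme through $x$ meeting this set. Its function field is a global field, and its generic point lifts to a point of $\operatorname{Spec}A[t^{-1}]$ over a finite extension.

Completing at a place above $x$, we get a homomorphism from $A$ to a non-archimedean local field for which $B$ maps to the integers and $|t|>1$. The resulting representation is distal on $\Lambda_f$ and not on $\Gamma$, contrary to Theorem \ref{distal}. The last assertion follows by taking for $A$ the coordinate ring of $\operatorname{Hom}(\Gamma,GL_N(\C))$.
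\end{proof}

\subsection{Two examples}\label{examples}

\begin{exa}
Let $n\geq2$. The divisor $(2g-2)(x_1+\dots+x_n)-nK_Y$ on a pointed curve $(Y;x_1,\dots,x_n)$ defines a section of the universal Jacobian, hence a representation
\[\rho:\Gamma\to H_1(\Sigma_g;\Z)\rtimes Sp_{2g}(\Z)\subset GL_{2g+1}(\Z).\]
Each $\rho(K_i)=(2g-2)H_1(\Sigma_g;\Z)$ is infinite. Fix a curve $Y$ with hyperelliptic involution $\iota$, and points $x_3,\dots,x_n$. Along the non-isotrivial family $x\mapsto(Y;x,\iota x,x_3,\dots,x_n)$, both the Jacobian and the section are constant. So $\rho(\Lambda_f)$ is trivial.
\end{exa}

\begin{exa}
Fix a squarefree polynomial $P$ of degree $2g$ and consider the non-isotrivial family $y^2=(x-t)P(x)$. Adjoining $\sqrt P$ gives \'etale double covers. Classically, their Prym variety is the Jacobian of $z^2=P(x)$, which does not depend on $t$. So the Prym representation of a finite index subgroup of $\Mod(\Sigma_g)$, which has infinite image, is finite on this family.
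\end{exa}

\section{Proof of Theorem \ref{nonlinear}}

\subsection{Idea of the proof}
Put $G=\Mod(\Sigma_g)$, and let $\cN=\Mod(\Sigma_g)[p]$ be generated by the $p$-th powers of all Dehn twists. We show that, for suitable $p$, the image of a certain Veech group is hyperbolically embedded in $G/\cN$. The Dehn filling theorem of \cite{DGO} then lets us kill one of its finite index subgroups.

We lift polygons to the curve graph by the method of Dahmani, Hagen and Sisto \cite{DHS}. Lifting bends paths in the Veech group by twists along individual cylinders, and the main work is to control the bent paths. The use of annular projections for products of large twists is in the spirit of \cite{CLM}.

\subsection{The curve graph and the double polygon}
Let $\gamma_1,\dots,\gamma_{2g}$ be a chain of curves filling $\Sigma_g$, and put
\[A=\{\gamma_1,\gamma_3,\dots,\gamma_{2g-1}\},\qquad B=\{\gamma_2,\gamma_4,\dots,\gamma_{2g}\}.\]
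For a multicurve $P$, let $T_P$ be the product of the twists along its components. Thurston's construction \cite{Th} applied to $(A,B)$ gives a flat surface of area one, affinely equivalent to the double regular $(2g+1)$-gon. Let $V<G$ be the stabilizer of its Teichm\"uller disc, and let $\cA$ be the $V$-orbit of $A$. The following facts are classical \cite{Th,Ve,Le}.
\begin{enumerate}
\item[(V1)] The group $V$ acts on the disc with finite kernel, through the triangle group $(2,2g+1,\infty)$. The latter is generated by the primitive parabolic $T_A$ and an element exchanging $A$ and $B$. The members of $\cA$ correspond bijectively to the parabolic fixed points, and consist of the cores of the $g$ cylinders in the corresponding direction. Two distinct members have no common component and fill $\Sigma_g$, so their union is connected.
\item[(V2)] Hyperbolic elements of $V$ are pseudo-Anosov, and a pseudo-Anosov class stabilizes only one Teichm\"uller disc.
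\end{enumerate}
We record two consequences of (V2). First, two distinct multicurves $P,P'$ lie together in $h\cA$ for at most one coset $hV$, because $T_PT_{P'}^{-1}$ is then hyperbolic. Second, if $h\notin V$, then $V\cap hVh^{-1}$ has no hyperbolic element, so it is finite or preserves a multicurve.

Let $\cF$ be the graph with vertex set $\cA$ whose edges are the $V$-translates of $\{A,B\}$. It is connected, and the neighbors of $A$ are the $T_A^mB$, $m\in\Z$. It is equivariantly quasi-isometric to the disc with its horoballs coned off. Let $(\cC,d)$ be the curve graph. Tang's theorem \cite{Ta} gives:
\begin{enumerate}
\item[(V3)] The natural map $\cF\to\cC$ is a quasi-isometric embedding.
\end{enumerate}

The graph $\cC$ is hyperbolic \cite{MM1}, and $G$ acts on it acylindrically \cite{Bo}. In particular, given $\epsilon$, only finitely many elements move each of two sufficiently distant points by at most $\epsilon$.

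Two curves \emph{cross} if their intersection number is positive. A set of curves crosses $s$ if one of its members does. If $x$ and $y$ cross $s$, then $d_s(x,y)$ is the diameter of the projection of $x\cup y$ to the annulus around $s$. There is a constant $c_0$, which bounds the projections of multicurves, with the following properties \cite{MM2,Be}.
\begin{enumerate}
\item[(C1)] If all vertices of a geodesic from $x$ to $y$ cross $s$, then $d_s(x,y)\leq c_0$.
\item[(C2)] If $s,t,x$ cross pairwise, then $\min(d_s(t,x),d_t(s,x))\leq c_0$.
\item[(C3)] Let $(P,P')$ be a $G$-translate of $(A,B)$, and $\mu=P\cup P'$. Let $M$ be a multitwist along $P$ with exponent $e$ at $s$, where $e=0$ if $s\notin P$. Then $d_s(\mu,M\mu)$ differs from $|e|$ by at most $c_0$.
\end{enumerate}
In (C3), if $s$ crosses $P$, one uses that $\mu$ and $M\mu$ both contain $P$. Otherwise it is the usual twisting estimate.

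\subsection{Strings}
A \emph{string} is a sequence of multicurves $A_0,\dots,A_\ell$, together with multitwists $M_j$ along $A_j$ for $0<j<\ell$, such that
\[(A_0,A_1)\in G\cdot(A,B),\qquad A_{j+1}=M_jA_{j-1}.\]
Then $(A_{j-1},A_j)=h_j(A,B)$ for some $h_j\in G$. The \emph{cosets} $h_jV$ of the string are well defined, and $h_{j+1}V=M_jh_jV$. Put $\mu_j=A_{j-1}\cup A_j$, so that $\mu_{j+1}=M_j\mu_j$.

Fix positive integers $p$ and $R$. A string is \emph{admissible} if there are integers $n_j$ with $|n_j|\leq p/2$ such that:
\begin{itemize}
\item the path $P_0=A$, $P_1=B$, $P_{j+1}=T_{P_j}^{n_j}P_{j-1}$ is a geodesic of $\cF$;
\item the $g$ exponents of $M_j$ are congruent to $n_j$ modulo $p$, and are equal to $n_j$ if $|n_j|<R$.
\end{itemize}
An index with $|n_j|\geq R$ is a \emph{bend}. All exponents of $M_j$ have absolute value at least $|n_j|$. Between bends the coset is constant, and the string is a translate of a geodesic of $\cF$. Substrings and reversals of admissible strings are admissible.

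From now on, constants and $O(\cdot)$ terms depend only on $g$ unless stated otherwise. Put $q=2^g$.

\begin{lem}\label{spread}
In an admissible string, let $j_0<\dots<j_m$, with $m\geq q$ and no bend strictly between consecutive $j_i$. Then any $s\in A_{j_0}$ and $t\in A_{j_m}$ are joined by a \emph{crossing path}: a sequence $s=s_0,\dots,s_m=t$ with $s_i\in A_{j_i}$ in which consecutive curves cross.
\end{lem}

\begin{proof}
Give each component of $A_j$ the area of its cylinder. The flat structures attached to $h_jV$ and $h_{j+1}V$ give the same areas, because $M_j$ fixes each component. The total area of a set of components takes at most $q$ values.

Let $S$ be a nonempty proper subset of $A_{j_i}$, and let $S'$ be the set of components of $A_{j_{i+1}}$ crossing it. In the common flat structure, the closed cylinders of $S'$ cover those of $S$. Since $A_{j_i}\cup A_{j_{i+1}}$ is connected, they also enter another cylinder of $A_{j_i}$. So $S'$ has larger area than $S$. Starting from $\{s\}$, we therefore reach all components after at most $q$ steps, and at every later step.
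\end{proof}

\begin{lem}\label{strings}
There are $c$ and $R_0$ such that, for $R\geq R_0$ and any $p$, every admissible string has the following properties.
\begin{enumerate}
\item The map $j\mapsto A_j$ is a $(c,c)$-quasi-geodesic in $\cC$.
\item If $j\neq l$, every component of $A_j$ crosses $A_l$. In particular a curve lies in at most one $A_j$.
\item Let $e(s)$ be the absolute value of the exponent of $T_s$ in $M_j$ if $s\in A_j$ with $0<j<\ell$, and let $e(s)=0$ for all other curves. Then $|d_s(\mu_1,\mu_\ell)-e(s)|\leq c$.
\end{enumerate}
\end{lem}

\begin{proof}
We first note that (1) and (2) imply (3), with a larger constant. By (1), the indices $j$ for which $\mu_j$ is within a given distance of $s$ lie in an interval of bounded length. If that distance is large enough, the Morse lemma and (C1) bound the contribution to $d_s$ of the two remaining parts of the string. The boundedly many other steps are estimated by (C3), and by (2) at most one of them has a nonzero exponent at $s$.

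Strings without bends satisfy (1) and (2) by (V3) and (V1), hence also (3). For a general string, let $B_0=A_0$, let $B_1,\dots,B_k$ be the multicurves at the bends, and let $B_{k+1}=A_\ell$. Property (3) for the unbent pieces, together with (C3), gives
\[d_s(B_{i-1},B_{i+1})\geq R-O(1)\qquad(s\in B_i,\ 1\leq i\leq k).\]

We claim that for $i<l$, every $s\in B_i$ crosses $B_l$, and $d_s(B_{i+1},B_l)\leq3c_0$. For $l=i+1$ this follows from (V1). Otherwise choose $t\in B_{i+1}$ crossing $s$. By induction on $l-i$, the curve $t$ crosses some $x\in B_l$, and $d_t(B_{i+2},x)\leq3c_0$. So $d_t(s,x)\geq R-O(1)>c_0$ if $R_0$ is large. Hence $s$ crosses $x$, and $d_s(t,x)\leq c_0$ by (C2). This proves the claim. Applied to substrings and reversals, it gives (2), as well as
\begin{equation}\label{large}
d_s(B_i,B_l)\geq R-O(1)\qquad(s\in B_j,\ i<j<l).
\end{equation}

By \eqref{large} and (C1), $B_j$ lies at bounded distance from a geodesic joining $B_0$ to $B_{j+1}$. Thus $d(B_0,B_{j+1})\geq d(B_0,B_j)+d(B_j,B_{j+1})-O(1)$. Summing and using (V3), we obtain
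\begin{equation}\label{length}
\ell=O\big(d(A_0,A_\ell)+k+1\big).
\end{equation}

It remains to bound $k$. Let $s_0,s_1,\dots$ be a crossing path through consecutive $B_i$. If $s_0$ crosses $s_m$, then $d_{s_m}(s_0,s_{m+1})$ is large by \eqref{large}, so $s_0$ crosses $s_{m+1}$. By Lemma \ref{spread}, every component of $B_i$ therefore crosses every component of $B_l$ when $l-i\geq q$.

Suppose that a curve $z$ crosses neither $s\in B_i$ nor $t\in B_l$, where $l-i>2q$. It crosses some component $x$ of the filling set $B_{i+q}\cup B_{i+q+1}$. Both $s$ and $t$ cross $x$, and $d_x(s,t)\leq2c_0$, contrary to \eqref{large}. So a curve can fail to cross a component of $B_i$ for at most $2q+1$ values of $i$.

Fix a geodesic from a component of $A_0$ to a component of $A_\ell$. For $q\leq i\leq k+1-q$, it has a vertex which fails to cross a component of $B_i$, by \eqref{large} and (C1). Hence $k=O(d(A_0,A_\ell)+1)$. With \eqref{length}, applied to all substrings, this proves (1).
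\end{proof}

\subsection{Strings with nearby ends}

\begin{prop}\label{separation}
There is $R_1\geq R_0$ with the following property. Let $R\geq R_1$, and let $p$ and $\epsilon$ be arbitrary. Let $(A_j)_{0\leq j\leq\ell}$ and $(A'_j)_{0\leq j\leq\ell'}$ be admissible strings with $d(A_0,A_0')\leq\epsilon$ and $d(A_\ell,A'_{\ell'})\leq\epsilon$. If $\ell$ is large enough in terms of $\epsilon$, the two strings have a coset in common.
\end{prop}

\begin{proof}
Primes will refer to the second string. By Lemma \ref{strings}(1) and hyperbolicity, we may trim both strings by an amount depending on $\epsilon$, so that their corresponding ends and their Hausdorff distance are within a constant $\epsilon_0$ depending only on $g$. Every long substring of the first is then \emph{matched} with a substring of the second whose ends are within $\epsilon_0$ of its own.

For two matched strings, call a curve \emph{interior} if its distance from the four ends exceeds a suitable constant. By (C1) and Lemma \ref{strings}(3), there is $c_1$ such that every interior curve $s$ satisfies
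\begin{equation}\label{match}
d_s(\mu_1,\mu_1')\leq c_1,\qquad |e(s)-e'(s)|\leq c_1.
\end{equation}

\smallskip
\emph{Step 1. For every $w$ there are $L(w)$ and $R(w)$ with the following property. Let $R\geq R(w)$. Suppose that, in some substring of length $L(w)$ of the first string, any $w$ consecutive indices include one with $|n_j|\geq R(w)$. Then there is a common coset.}

Take $L(w)$ large, and pass to this substring and a matched one. Their total length is $O(L(w))$. If $R(w)$ is large enough, there is a number $\tau$ with
\[10(c+c_0+c_1)<\tau<R(w)-c_1\]
such that no $|n_j|$ or $|n'_j|$ lies in $[\tau-c_1,\tau+c_1]$. No $e(s)$ or $e'(s)$ lies there either.

List in order the $A_j$ with $|n_j|>\tau$ as $B_1,B_2,\dots$, and define $B'_1,B'_2,\dots$ likewise. These lists include all bends. By \eqref{match}, an interior curve $s$ lies in some $B_{\nu(s)}$ if and only if it lies in some $B'_{\nu'(s)}$.

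Let $s,t$ be two such curves which cross. Apply Lemma \ref{strings}(3) to the substring ending at $B_{\nu(s)}$. It gives $d_t(\mu_1,s)\leq c$ if $\nu(s)<\nu(t)$, and $d_t(\mu_1,s)\geq\tau-c-c_0$ if $\nu(s)>\nu(t)$. The same holds in the second string. By \eqref{match},
\[\nu(s)<\nu(t)\iff\nu'(s)<\nu'(t).\]
So $\phi=\nu'-\nu$ is nondecreasing along interior crossing paths through consecutive $B_i$, and nonincreasing along those through consecutive $B_i'$.

For $L(w)$ large, the middle third of the first substring contains at least $q+2$ of the $B_i$. Let $s,t$ be components of these, with $\nu(t)\geq\nu(s)+q$. By Lemma \ref{strings}(1), all curves between them in either string are interior. Lemma \ref{spread} gives $\phi(s)\leq\phi(t)$. Hence $\nu'(t)\geq\nu'(s)+q$, and the same lemma in the second string gives $\phi(s)\geq\phi(t)$.

Fixing $s$, we see that $\phi$ is constant on some $B_i\cup B_{i+1}$. Since all our multicurves have $g$ components, $(B_i,B_{i+1})=(B'_{i'},B'_{i'+1})$ for some $i'$. This pair lies in $h\cA$ for a coset $hV$ of each string. By (V2), the two cosets are equal.

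\smallskip
\emph{Step 2.} Suppose that there is no common coset. Fix a large constant $w_0$, and assume $R\geq R(w_0)+c_1$. By Step 1, every substring of length $L(w_0)$ contains a \emph{quiet window}, meaning $w_0$ consecutive indices with $|n_j|<R(w_0)$.

Let $j<k$ bound the middle third of a quiet window, and let $j'<k'$ be matched indices. By \eqref{match} and Lemma \ref{strings}(1), the exponents of the second string from $j'$ to $k'$ are smaller than $R(w_0)+c_1$ in absolute value. So the multicurves
\[P=h_j^{-1}A_k,\qquad P'=(h'_{j'})^{-1}A'_{k'}\]
belong to a finite set depending only on $g$. They are far from $B$, as $w_0$ is large. The element $x=h_j^{-1}h'_{j'}$ sends $B$ within $\epsilon_0$ of $B$, and $P'$ within $\epsilon_0$ of $P$. By acylindricity, $x$ lies in a finite set depending only on $g$. Moreover $x\notin V$, since there is no common coset.

Suppose that two quiet windows, at $j_1<j_2$, give the same $x$, and that neither string has a bend between them. Then
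\[h_{j_1}^{-1}h_{j_2}=x\,(h'_{j_1'})^{-1}h'_{j_2'}\,x^{-1}\in V\cap xVx^{-1}.\]
This group has bounded orbits in $\cC$, by (V2). So $d(A_{j_1},A_{j_2})$, and hence $j_2-j_1$, is bounded in terms of $g$. By the pigeonhole principle, matched substrings without bends therefore have bounded length.

By \eqref{match}, an interior bend of the second string forces a nearby index of the first with $|n_j|\geq R-c_1$. So there is $w_1$, depending only on $g$, such that any $w_1$ consecutive indices of the first string include one with $|n_j|\geq R-c_1$. Put
\[R_1=\max(R_0,R(w_0),R(w_1))+c_1.\]
For $R\geq R_1$ and $\ell$ large, Step 1 with $w=w_1$ gives a common coset, a contradiction.
\end{proof}

\subsection{Lifting polygons}
We use the following result \cite[Corollary 3.6, Proposition 5.1]{DHS}, which rests on \cite{Da}. It is stated in this form in \cite[\S2.2]{MS}.

\begin{theorem}\label{greendlinger}
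For every $\Theta$ there are arbitrarily large $p$ for which $\cN$ carries a complexity function, with values in a well-ordered set, having the following property. For every curve $x$ and every $\gamma\in\cN\setminus\{1\}$, there are a curve $s$ and $\sigma\in\langle T_s^p\rangle$ such that $\sigma\gamma$ has smaller complexity than $\gamma$, and either $x$ does not cross $s$, or $d_s(x,\gamma x)$ is defined and exceeds $\Theta$.
\end{theorem}

Fix $R=R_1$, then $\Theta=4(R+c+c_0)$, and then $p\geq7$ as in the theorem. Put $\overline G=G/\cN$ and $\overline\cC=\cC/\cN$.

A \emph{side} is either a lift of a geodesic of $\overline\cC$, or an admissible string with a chosen initial curve in $A_0$ and terminal curve in $A_\ell$. Two geodesic sides are \emph{equivalent} if they lift the same geodesic. Two strings of the same length are equivalent if they have the same sets $\cN h_jV$ and their chosen curves have the same images in $\overline\cC$.

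\begin{lem}\label{lift}
Consider a concatenation of at most four sides from a curve $x$ to $\gamma x$, where $\gamma\in\cN$. The sides can be replaced by equivalent ones which form a closed polygon.
\end{lem}

\begin{proof}
Among all replacements, choose one for which $\gamma$ has least complexity. Suppose $\gamma\neq1$, and take $s,\sigma$ from Theorem \ref{greendlinger}. We construct a replacement from $x$ to $\sigma\gamma x$, which is a contradiction.

If the initial curve of some side does not cross $s$, it is fixed by $\sigma$. We then apply $\sigma$ to this side and all later ones. Otherwise some side has ends $y,y'$ with $d_s(y,y')>R+c+c_0$. If this side is a geodesic, then by (C1) one of its vertices is fixed by $\sigma$, and we apply $\sigma$ to everything after that vertex. If it is a string, then $e(s)>R$ by Lemma \ref{strings}(3), so $s\in A_j$ for a bend $j$. We replace $M_j$ by $\sigma M_j$ and translate everything after $A_j$ by $\sigma$. The new string is admissible, with the same integers $n_j$, and is equivalent to the old one.
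\end{proof}

\begin{prop}\label{embedded}
The graph $\overline\cC$ is hyperbolic. Let $\overline V$ be the image of $V$ in $\overline G$, and $o$ the image of $\gamma_1$ in $\overline\cC$.
\begin{enumerate}
\item The group $\overline V$ surjects with finite kernel onto the triangle group $(2,2g+1,p)$. Its orbit map $\overline V\to\overline\cC$ is a quasi-isometric embedding.
\item For every $\epsilon$ there is $L$ with the following property. If $h\in\overline G$, and two points of $\overline Vo$ at distance at least $L$ both lie within $\epsilon$ of $h\overline Vo$, then $h\in\overline V$.
\end{enumerate}
\end{prop}

\begin{proof}
Geodesic triangles lift by Lemma \ref{lift}, so $\overline\cC$ is hyperbolic, as in \cite{DHS}.

Let $\cN_V\subset\cN$ be the normal closure of $T_A^p$ in $V$. The group $V/\cN_V$ surjects with finite kernel onto the triangle group $(2,2g+1,p)$. It acts properly and cocompactly on the graph $\cF/\cN_V$.

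Given $v\in V$, take a shortest path in $\cF$ from $A$ to the set $\cN_VvA$, and let $\ell(v)$ be its length. At each vertex $P$ in turn, apply a power of $T_P^p$ to the rest of the path so as to make $|n_j|\leq p/2$. The result is still a shortest path. When $\ell(v)>0$, it is an admissible string from $\gamma_1$ to a curve of $\cN v\gamma_1$, all of whose cosets are $V$.

Apply Lemma \ref{lift} to this string and a geodesic from $vo$ to $o$. By Lemma \ref{strings}(1), the distance from $o$ to $vo$ is at least $\ell(v)/c-O(1)$. Hence the orbit map $V/\cN_V\to\overline\cC$ is a quasi-isometric embedding. In particular $V/\cN_V\to\overline V$ has finite kernel. The triangle group has no nontrivial finite normal subgroup, so (1) follows.

For (2), lift $h$ to $G$. Join the two given points by the image of an admissible string with all cosets equal to $V$. Join the two nearby points of $h\overline Vo$ by the image of one with all cosets equal to $hV$. Add two geodesics of length at most $\epsilon$. After translating by elements of $\cN$, these four sides can be concatenated, and Lemma \ref{lift} closes them up. If $L$ is large, Proposition \ref{separation} gives a common coset of the two new strings. Thus $\cN V=\cN hV$.
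\end{proof}

\subsection{Conclusion of the proof}
Property (2) is called geometric separation in \cite{DGO}. We use two results from there.
\begin{itemize}
\item If a group acts on a hyperbolic space, a geometrically separated subgroup acting properly with quasi-convex orbits is hyperbolically embedded \cite[Theorem 4.42]{DGO}.
\item If $H$ is hyperbolically embedded in a group, there is a finite subset of $H\setminus\{1\}$ such that, for every $H_0\lhd H$ avoiding it, the normal closure of $H_0$ in that group is a free product of conjugates of $H_0$ \cite[Theorem 2.27]{DGO}.
\end{itemize}
By Proposition \ref{embedded}, $\overline V$ is hyperbolically embedded in $\overline G$. It is virtually a closed hyperbolic surface group, hence infinite and residually finite. So it has a finite index normal subgroup $H_0$ whose normal closure $W$ in $\overline G$ is a free product of conjugates of $H_0$.

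Suppose that $W$ has finite index. The group $G$ has property FA \cite{CV}, so its infinite quotient $\overline G$ has one end, by Stallings' theorem. Hence the free product has a single factor, and $\overline V$ has finite index in $\overline G$. Every translate of the unbounded set $\overline Vo$ is then at finite Hausdorff distance from it. Proposition \ref{embedded}(2) gives $\overline V=\overline G$.

So $G$ surjects onto the non-abelian Fuchsian group $(2,2g+1,p)$. In a Fuchsian group, commutation is a transitive relation on nontrivial elements. The twists along nonseparating curves are conjugate, generate $G$, and have a connected commutation graph. The image of $G$ is therefore abelian, a contradiction. We conclude that $\overline G/W$ is infinite.

Finally, let $\Lambda$ be a torsion-free finite index subgroup of $V$ whose image lies in $H_0$. The quotient $C$ of the Teichm\"uller disc by $\Lambda$ has finite area. It is thus an algebraic curve, and it carries a non-isotrivial algebraic family $f:C\to\mathcal M_g$ with $\Lambda_f=\Lambda$. This subgroup has trivial image in the infinite group $\overline G/W$, which proves Theorem \ref{nonlinear}. \qed

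\end{document}
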